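\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}\newcommand{\fH}{\mathfrak{H}}\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\I}{\mathbb{I}}\newcommand{\Lam}{\Lambda}\newcommand{\tH}{\tilde{H}}\newcommand{\bc}{\bar{\chi}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\tr}{tr}
\newcommand{\Fr}{\mathrm{Fr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\title{Adjoint $L$-values on Eisenstein components of $\Lam$-adic Hecke algebras}
\author{Claude}
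\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\ge5$, we prove the adjoint main conjecture in the weight variable on every Eisenstein component of Hida's Hecke algebra, Gorenstein or not. We also prove the $p$-part of the Bloch--Kato conjecture for $L(\ad^0f,1)$, for newforms of any weight $k\ge3$, at every good ordinary Eisenstein prime $p\ge 5$.
\end{abstract}

\maketitle

\section{Introduction}

One of the main uses of the Gorenstein property of a Hecke algebra is to relate adjoint $L$-values, congruences and Selmer groups. Wake \cite{Wa} showed that class groups of cyclotomic fields can destroy this property at an Eisenstein maximal ideal. We show that the class number formula for the adjoint holds there regardless.

\subsection{Notation}\label{notation}
Let $p\ge5$ be a prime, and fix $\overline{\Q}_p\cong\C$. Let $E/\Q_p$ be a finite extension, which we enlarge freely, with integers $\cO$ and residue field $\F$. Let $\epsilon$ be the cyclotomic character, $\omega$ its reduction, and $G_p\supset I_p$ the decomposition and inertia groups at $p$. For an eigenform $g$, let $V_g$ be the Galois representation on which the geometric Frobenius $\Fr_\ell$ has trace $a_\ell(g)$.

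Let $\Sigma$ be a finite set of primes other than $p$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{p,\infty\}$, and $\Delta$ the $p$-part of $\prod_{\ell\in\Sigma}\F_\ell^\times$. Fix characters $\bc_1,\bc_2:G\to\F^\times$ with $\bc_1\bc_2$ odd and $\bc_1$ unramified at $p$. Let $\Lam=\cO[[1+p\Z_p]]$, and let $\kappa:I_p\to\Lam^\times$ be the universal lift of $\bc_2|_{I_p}$ factoring through $\epsilon$.

Consider the ordinary $p$-stabilized cuspidal newforms $g$ of weight at least $2$ such that $V_g$ is a representation of $G$ with semisimplified reduction $\bc_1\oplus\bc_2$, and $a_p(g)\equiv\bc_1(\Fr_p)$. We assume that there is at least one. The \emph{Eisenstein component} $\h$ is the closed $\Lam$-subalgebra of $\prod_g\overline{\Z}_p$ generated by $U_p$ and the $T_\ell$ for $\ell\notin\Sigma\cup\{p\}$. Here $\Lam$ acts through $\det V_g|_{I_p}$.

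Let $\lambda:\h\to\I$ be either a \emph{family}, meaning that $\I$ is the normalization of an irreducible component, or a \emph{classical point}, meaning that $\I=\cO$ and $\lambda$ comes from one of the forms $g$. Extend $\lambda$ to $\h\otimes_\Lam\I$. Its congruence ideal is
$$\eta_\lambda=\lambda\big(\mathrm{Ann}_{\h\otimes_\Lam\I}(\ker\lambda)\big).$$
The representation attached to $\lambda$ over $\mathrm{Frac}(\I)$ has a line on which $G_p$ acts by an unramified character. Let $T_\lambda$ be the $\I[G]$-module generated by a non-zero vector of this line.

Let $W=\ad^0T_\lambda$, and let $W^0\supset W^+$ be the submodules preserving and killing the line. Let $U\subset C^\bullet(G_p,W^0)$ be the inverse image of $C^\bullet(G_p/I_p,W^0/W^+)$. The Selmer complex is the mapping fibre of
$$C^\bullet(G,W)\to C^\bullet(G_p,W)/U,$$
and we write $\tH^i(W)$ for its cohomology. The same definition applies after tensoring $W$ with a module over a localization of $\I$. Cochains are always continuous, with values in a finitely generated $\I$-submodule.

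\subsection{Statement of Results}
Away from Eisenstein primes, the method of Taylor and Wiles \cite{Wi} gives the following.

\begin{thm}[Diamond--Flach--Guo \cite{DFG}]\label{dfg}
Let $f$ be a newform of weight $k\ge2$ and level $N$, with $p\nmid Nk!$. Suppose that the reduction of $V_f$ is absolutely irreducible over the quadratic subfield of $\Q(\zeta_p)$. Then the $p$-part of the Bloch--Kato conjecture holds for $L(\ad^0f,1)$.
\end{thm}

In a family, $\eta_\lambda$ plays the role of the adjoint $p$-adic $L$-function \cite{H2}, and the main conjecture compares it with a Selmer group. Our first result proves this comparison on Eisenstein components.

\begin{thm}\label{main}
Let $\lambda:\h\to\I$ be a family or a classical point. At every height one prime of $\I$, including the Eisenstein primes and the primes above $p$, we have
$$\eta_\lambda=|\Delta|\cdot\mathrm{char}_\I\,\tH^2(\ad^0T_\lambda).$$
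\end{thm}

Here a module that is not torsion has characteristic ideal $0$. The factor $|\Delta|$ accounts for congruences between a form and its twists. Our second result passes to complex $L$-values.

\begin{thm}\label{bk}
Let $f$ be a newform of weight $k\ge3$, level $N$ and any character. Suppose that $p\ge5$, that $p\nmid N$, that $f$ is ordinary at $p$, and that the reduction of $V_f$ is reducible. Then the $p$-part of the Bloch--Kato conjecture holds for $L(\ad^0f,1)$.
\end{thm}

The conjecture is recalled in section \ref{conj}. The weight need not be smaller than $p$.

\begin{rems}
Eisenstein Hecke algebras have been compared with deformation rings by Skinner--Wiles \cite{SW1}, Berger--Klosin \cite{BeK} and Wake--Wang-Erickson \cite{WWE}, among others, under vanishing, cyclicity or finiteness conditions on class groups. We impose no such condition. We also allow imprimitive characters, $p\mid\varphi(N)$, and $\bc_1|_{G_p}=\bc_2|_{G_p}$, all of which are excluded in \cite{Wa}. Finiteness of adjoint Selmer groups is known by Newton--Thorne \cite{NT}, and effective bounds are studied in \cite{KP}.

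Theorem \ref{main} cannot be obtained by identifying $\h$ with the deformation ring of a residual representation. In the example of \cite{Wa}, the ordinary non-split residual extensions already form a projective space of positive dimension, so that ring is not finite over $\Lam$.

We do not treat the cyclotomic variable. Theorem \ref{main} includes weight two and levels divisible by $p$, but we do not carry out the comparison of periods in those cases.
\end{rems}

\begin{cor}
Let $f$ be a newform of weight $k\ge3$ and level $N$. The $p$-part of the Bloch--Kato conjecture for $L(\ad^0f,1)$ holds whenever $p\nmid Nk!(2k-1)(2k-3)$.
\end{cor}
\begin{proof}
We have $p>k$. If the reduction of $V_f$ is reducible, then $f$ is ordinary by Fontaine--Laffaille theory, and Theorem \ref{bk} applies. Otherwise Theorem \ref{dfg} applies, unless the reduction is induced from the quadratic subfield of $\Q(\zeta_p)$. In that case the projective image of $I_p$ has order two, which forces $2(k-1)=p\pm1$.
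\end{proof}

\subsection{Outline of the proof}
We replace the deformation ring by the scheme $Z$ of representations that are generated by their unramified line. It is proper over $\Lam$, but in general neither finite nor flat. It is the zero scheme of a section of a vector bundle of rank $n$ on a smooth $\Lam$-scheme of relative dimension $n$.

In section 2, we show that the Koszul complex of such a section has cohomology only in degree zero, where it gives a finite free $\Lam$-algebra. Serre duality then expresses the congruence ideals of this algebra as Jacobian determinants. In section 3, we construct $Z$ and identify the algebra with $\h$. The tangent spaces of $Z$ are Selmer groups, so Theorem \ref{main} follows. In section 4, we show that $T_\lambda$ is the lattice provided by the modular curve. In section 5, we compute its period and deduce Theorem \ref{bk}.

The main arithmetic inputs are the theorems of Skinner--Wiles and Pan, of Newton--Thorne, and of Ohta. Projective moduli of residually reducible representations go back to Kisin and Wang-Erickson \cite{WE}, and graded models like ours are used in \cite{JNW}. The estimate in Lemma \ref{lines} is of a kind familiar from geometric invariant theory \cite{Te}. Proposition \ref{jac} is a projective version of a formula of Tate \cite[Appendix]{MR}.

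\subsection{Remarks on the Notation}
We use cohomological Galois representations and the usual Hecke operators, so the unramified constituent at $p$ is a subrepresentation. The paper \cite{Wa} uses dual Hecke operators. We allow arbitrary ramification at $\Sigma$, and accordingly omit the Hecke operators and Euler factors there. The letter $W^+$ refers to the ordinary filtration, whereas $W^-$ in section 5 is an eigenspace of complex conjugation.

\section{Duality}

This section is pure algebraic geometry. Its purpose is to compute a congruence ideal without assuming that the algebra is Gorenstein.

\subsection{}\label{Y}
Let $A$ be a regular local ring, and let $r,s\ge1$ and $t\ge2$. Grade the ring
$$P=A[x_1,\dots,x_t,y_1,\dots,y_r,z_1,\dots,z_s,u,v][1/\delta]$$
by $\Z^2$, giving $x_i,y_i,z_i,u,v$ the degrees $(0,0)$, $(1,-1)$, $(-1,1)$, $(1,0)$, $(0,1)$ respectively. Here $\delta$ is a polynomial of degree zero. Let
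$$Y=\mathrm{Proj}\bigoplus_{j\ge0}P_{(j,j)}.$$
This graded ring is generated over $P_0$ by $uv$, the $u^2z_j$ and the $v^2y_i$. The corresponding charts are obtained by setting both members of $\{u,v\}$, $\{u,z_j\}$ or $\{v,y_i\}$ equal to $1$. Thus $Y$ is projective over $P_0$, and smooth over $A$ of relative dimension $n=t+r+s$.

For $w\in\Z^2$, let $\cL_w$ be the invertible sheaf of fractions of degree $w$, and put $\cL=\cL_{(1,1)}$. The Euler sequence gives $\Omega^n_{Y/A}\cong\cL_{-w}$, where $w$ is the sum of the degrees of the variables.

\begin{lem}\label{lines}
We have $H^0(Y,\cL_w)=P_w$. If $q>0$ and $H^q(Y,\cL_w)\ne0$, then $\min(w_1,w_2,w_1+w_2)\le-q-1$.
\end{lem}
\begin{proof}
The cohomology of $Y_1=\{u\ne0\}$ is computed by the \v{C}ech complex of $P[1/u]$ for the sequence $v,z_1,\dots,z_s$. It is $P[1/u]_w$ in degree $0$. The only other cohomology is in degree $s$, and is spanned by monomials in which $v$ and every $z_j$ have negative exponent. These have $w_2\le-s-1$. Symmetrically, the higher cohomology of $Y_2=\{v\ne0\}$ lies in degree $r$ and requires $w_1\le-r-1$.

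The intersection $Y_1\cap Y_2$ is affine. The map $P[1/u]_w\oplus P[1/v]_w\to P[1/uv]_w$ has kernel $P_w$, and is surjective unless $w_1+w_2\le-2$. Now apply Mayer--Vietoris.
\end{proof}

\subsection{}\label{Z}
Let $h_1,\dots,h_n\in P$ be homogeneous elements, possibly zero, distributed as follows:
\begin{equation*}\tag{*}
\begin{array}{c|ccccc}
\text{degree}&(0,0)&(1,-1)&(-1,1)&(1,0)&(0,1)\\ \hline
\text{number}&t-2&r-1&s-1&2&2
\end{array}
\end{equation*}
Let $Z\subset Y$ be their zero scheme, and $\cK$ their Koszul complex on $Y$, in degrees $-n,\dots,0$. We assume that $Z$ is proper over $A$. We do not assume that the $h_i$ form a regular sequence.

\begin{prop}\label{dual}
The complexes $R\Gamma(Y,\cK)$ and $R\Gamma(Y,\cK\otimes\cL)$ are finite free $A$-modules in degree zero, and commute with base change. The first is a quotient ring $\cA$ of $P_0$. The second is a quotient of $P_{(1,1)}$, and is isomorphic to $\Hom_A(\cA,A)$ as a $P_0$-module.
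\end{prop}
\begin{proof}
For each degree in (*), both coordinates and their sum are at most $1$. So a summand $\cL_w$ of $\cK^{-i}$ or $\cK^{-i}\otimes\cL$ has $\min(w_1,w_2,w_1+w_2)\ge-i$. By Lemma \ref{lines}, the only term of total degree $\ge0$ in either hypercohomology spectral sequence is $P_0$, respectively $P_{(1,1)}$. Both complexes therefore lie in $D^{\le0}$, and their $H^0$ are quotients of these modules.

Put $\mathbb{D}=R\mathcal{H}om(-,\Omega^n_{Y/A}[n])$. The degrees of the $h_i$ add up to those of the variables plus $(1,1)$. Hence $\mathbb{D}\cK\cong\cK\otimes\cL$. The cohomology sheaves of $\cK$ are supported on $Z$, which is proper. So $R\Gamma(\cK)$ is a perfect complex of $A$-modules, and Grothendieck duality gives
$$R\Gamma(\cK\otimes\cL)\cong R\Hom_A(R\Gamma(\cK),A).$$
A perfect complex that lies in $D^{\le0}$ together with its dual is a free module. Base change holds because the terms of the \v{C}ech complexes are $A$-flat.
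\end{proof}

\begin{prop}\label{jac}
Suppose that $A$ is a discrete valuation ring. Let $\zeta\in Z(A)$, and let $\lambda:\cA\to A$ be evaluation at $\zeta$. Then
$$\lambda(\mathrm{Ann}_\cA\ker\lambda)=\mathrm{Fitt}_A(\zeta^*\Omega_{Z/A}).$$
\end{prop}
\begin{proof}
The natural map $\pi:\cK\to\zeta_*A$ induces $\lambda$ on cohomology. By functoriality of duality, $\mathbb{D}\pi:\zeta_*A\to\cK\otimes\cL$ sends a generator to $\lambda\in\Hom_A(\cA,A)$.

Near the closed point of $\zeta$, choose a regular sequence $f_1,\dots,f_n$ defining $\zeta$, and write $h_i=\sum m_{ij}f_j$. The matrix $\zeta^*m$ presents $\zeta^*\Omega_{Z/A}$. The map $\pi$ is represented by the map $\bigwedge^\bullet m$ of Koszul complexes, so $\mathbb{D}\pi$ is multiplication by $\det m$ in degree zero. Consequently the evaluation map
$$\mathrm{ev}:\Hom_A(\cA,A)=H^0(\cK\otimes\cL)\to\zeta^*\cL\cong A$$
sends $\lambda$ to $\det\zeta^*m$, up to a unit.

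The map $\mathrm{ev}$ is $\cA$-linear, so it is given by an element $\theta\in\mathrm{Ann}_\cA\ker\lambda$, and $\lambda(\theta)$ generates the Fitting ideal. If $\lambda(\mathrm{Ann}\ker\lambda)=0$, we are done. Otherwise $\lambda$ splits off a factor of $\cA\otimes\mathrm{Frac}(A)$, and $\mathrm{Ann}\ker\lambda$ has rank one. Since $P_{(1,1)}$ generates $\cL$, the map $\mathrm{ev}$ is surjective. So $\theta$ is a primitive vector of $\cA$, and generates $\mathrm{Ann}\ker\lambda$.
\end{proof}

\section{Moduli of Galois representations}

Here we realize $\h$ as the algebra $\cA$ of section 2, and prove Theorem \ref{main}. We use the following result. Let $d_0$ be the Teichm\"uller lift of $\bc_1\bc_2$.

\begin{thm}[Skinner--Wiles \cite{SW2}; Pan {\cite[Theorems 5.1.2 and 6.1.2]{P}}]\label{pan}
\ 
\begin{enumerate}
\item Consider pseudocharacters of $G$ lifting $\bc_1+\bc_2$ with determinant $d_0$, together with a lift $\psi$ of $\bc_1|_{G_p}$ such that the restriction to $G_p$ is $\psi+d_0\psi^{-1}$. Their universal ring is finite over the Iwasawa algebra acting through $\psi|_{I_p}$.
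\item An irreducible $p$-adic representation of $G$ with reduction $\bc_1\oplus\bc_2$, whose restriction to $I_p$ is an extension of $\epsilon^{1-k}$ by the trivial character with $k\ge2$, is $V_g$ for a newform $g$ of weight $k$.
\end{enumerate}
\end{thm}

\subsection{}
Let $B$ be a local ring which is a $\Lam$-algebra. An \emph{ordinary pair} over $B$ is a free $B$-module $T$ of rank two with an action of $G$, and a direct summand $L$ of rank one, such that:
\begin{enumerate}
\item[(a)] $L$ generates $T$ over $B[G]$;
\item[(b)] $G_p$ acts on $L$ by an unramified character $\alpha$, and $\det T|_{I_p}=\kappa$;
\item[(c)] the matrix coefficients are continuous maps to a finitely generated $\Lam$-submodule of $B$;
\item[(d)] the values of $\tr T$ and $\alpha$ generate a finite local $\Lam$-algebra $B_0$ with residue field $\F$, and reduce to $\bc_1+\bc_2$ and $\bc_1|_{G_p}$.
\end{enumerate}

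\begin{prop}\label{moduli}
There is a scheme $Z\subset Y$ as in section \ref{Z}, with $A=\Lam$, such that $Z(B)$ is the set of isomorphism classes of ordinary pairs over $B$. The image of $P_0$ in $H^0(Z,\cO_Z)$ is generated by the values of $\tr T$ and $\alpha$. We have $\cL|_Z=\mathcal{H}om(L,T/L)$, and the image of $P_{(1,1)}$ is the $P_0$-span of the maps $L\to T/L$ induced by elements of $G$.
\end{prop}
\begin{proof}
\emph{A presentation.} In \emph{case I}, where $\bc_1|_{G_p}\ne\bc_2|_{G_p}$, choose $\sigma\in G_p$ of pro-order prime to $p$ with $\bc_1(\sigma)\ne\bc_2(\sigma)$. Otherwise, in \emph{case II}, let $\sigma$ be a complex conjugation. Let $R$ be the universal complete local $\cO$-algebra for lifts
$$\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix}$$
of $\bc_1\oplus\bc_2$ with $\rho(\sigma)$ diagonal, and with $c|_{G_p}=0$ in case I. Conjugation by the diagonal torus grades every $R/\m_R^j$, with $a,d$ in degree $0$, $b$ in degree $(1,-1)$ and $c$ in degree $(-1,1)$. The functions $a,d$ are linear combinations of $\tr\rho(g)$ and $\tr\rho(g\sigma)$, and
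$$b(g)c(g')=a(gg')-a(g)a(g').$$
So the degree zero part of $R$ is topologically generated by traces.

The tangent and obstruction spaces are $H^1$ and $H^2$ of $G$ with coefficients in $\ad(\bc_1\oplus\bc_2)$. The exception is the entry $c$ in case I, for which one takes cohomology relative to $G_p$. The usual obstruction map commutes with extension of $\F$ and with the torus, so it respects degrees.

The Euler characteristic formulas give $h^1-h^2=2$ for the diagonal, and $h^1-h^2=1$ for $b$ and for $c$ in case II. For $c$ in case I they give $h^1=h^2$, provided that $H^2(G,\bc_2/\bc_1)\to H^2(G_p,\bc_2/\bc_1)$ is surjective. By Poitou--Tate duality this holds unless $\Sigma=\emptyset$ and $\bc_2/\bc_1=\omega$, in which case $h^1=0$. But $h^1>0$: over a large enough $E$, an irreducible $V_g$ has a lattice with split reduction, and this gives a lift with $c\ne0$.

Thus $R$ is a quotient of $\cO[[x_1,\dots,x_{t'},y_1,\dots,y_r,z_1,\dots,z_s]]$ with $r,s\ge1$. There are $t'-2$ relations of degree $0$ and $r-1$ of degree $(1,-1)$. In degree $(-1,1)$ there are $s$ relations in case I, and $s-1$ in case II. We may take the variables to be matrix entries, less their Teichm\"uller constants.

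\emph{The equations.} Extend scalars to $\Lam$, and let $(u,v)$ be the coordinates of a generator $e_L$ of $L$. Choose $\tau\in I_p$ such that $\epsilon(\tau)$ generates $\Z_p^\times$.

In case I, put $t=t'$. Multiply one relation of degree $(-1,1)$ by $u$, and add the equations
$$v,\qquad u(a(\tau)-1),\qquad u(\det\rho(\tau)-\kappa(\tau)).$$
The factors $u$ are harmless, since $v=0$ makes $u$ invertible on $Y$.

In case II, put $t=t'+1$, the new variable recording $\alpha(\Fr_p)$. Add the five equations
$$\det\rho(\tau)=\kappa(\tau),\qquad\rho(\tau)e_L=e_L,\qquad\rho(\Fr_p)e_L=\alpha(\Fr_p)e_L.$$
They express (b), because $\rho|_{G_p}$ is residually an unramified scalar, and $\tau$ and $\Fr_p$ generate the maximal pro-$p$ quotient of $G_p$.

In both cases the equations have the degrees (*). They define a closed subscheme $Z$ of $\hat Y$, the base change of $Y$ (with $\delta=1$) to the completion $\hat P_0$ at the origin.

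\emph{Properness.} Let $S$ be the image of $\hat P_0$ in $H^0(Z,\cO_Z)$. It is topologically generated over $\Lam$ by traces and $\alpha$. Write $\det\rho=d_0\xi^2$ with $\xi:G\to1+\m_S$. Then $\xi$ factors through $(1+p\Z_p)\times\Delta$, and $\xi|_{I_p}$ takes values in the image of $\Lam$. Theorem \ref{pan}(1), applied to $\xi^{-1}\tr\rho$ and $\psi=\xi^{-1}\alpha$, shows that $S$ is finite over $\Lam$. So $Z$ is proper.

\emph{Polynomial equations.} For each generator $x_i$ or $y_iz_j$ of $P_0$, choose a distinguished polynomial in that generator which vanishes in $S$. Let $\mathfrak a$ be the ideal they generate. By Weierstrass division, $Y$ and $\hat Y$ agree modulo $\mathfrak a^2$. Replace our equations by homogeneous polynomials congruent to them modulo $\mathfrak a^2$, with zero scheme $Z'\subset Y$. Then $Z'\cap V(\mathfrak a^2)=Z=Z'\cap V(\mathfrak a)$, so $Z$ is open and closed in $Z'$. The image of $Z'\smallsetminus Z$ in $\mathrm{Spec}\,P_0$ is closed and misses $V(\mathfrak a)$. We remove it by inverting some $\delta\equiv1\bmod\mathfrak a$.

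\emph{Points.} On $Z$ we have
$$e_L\wedge\rho(g)e_L=c(g)u^2+(d(g)-a(g))uv-b(g)v^2.$$
Using the idempotents of $\rho(\sigma)$, we see that these sections have the same span as $uv$, the $u^2z_j$ and the $v^2y_i$. This proves the last assertion, and shows that (a) is the condition of lying in a chart of $Y$. So each point of $Z(B)$ gives an ordinary pair.

Conversely, given a pair, choose an eigenbasis for $\sigma$; it is unique up to the torus. Then $a,d$ take values in $B_0$, and $b(g)c(g')\in\m_{B_0}$. Consider the graded algebra
$$B'=B_0[\,b(g)X,\ c(g)X^{-1}:g\in G\,]\subset B[X^{\pm1}].$$
It has the maximal ideal $\mathfrak n=\m_{B_0}\oplus\bigoplus_{w\ne0}B'_w$, and each $B'_w$ is finite over $B_0$. The conjugate of $\rho$ by $\mathrm{diag}(X,1)$ gives graded maps $R\to B'/\mathfrak n^j$. Passing to the limit in each degree and putting $X=1$ gives the required point. It is unique, since its coordinates are read off from $\rho$, $\alpha$ and $e_L$.
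\end{proof}

\begin{lem}\label{tangent}
Let $\zeta\in Z(B)$ correspond to $(T,L)$, and let $W=\ad^0T$. For every $B$-module $X$,
$$\Hom_B(\zeta^*\Omega_{Z/\Lam},X)=\tH^1(W\otimes X)\oplus\Hom(\Delta,X).$$
\end{lem}
\begin{proof}
The left side classifies lifts of $(T,L)$ to $B\oplus X$. A lift consists of a cocycle $z$ in $\mathrm{End}(T)\otimes X$ and a displacement $m\in(W/W^0)\otimes X$ of the line. Condition (b) says that $z|_{G_p}$, corrected by the coboundary of $m$, preserves $L$ and has unramified diagonal entries. Modulo isomorphism, the trace zero part of these data is a class in $\tH^1$. The scalar part is a homomorphism $G\to X$ unramified at $p$.
\end{proof}

\subsection{}
Let $k\ge3$ satisfy $\bc_2|_{I_p}=\omega^{1-k}$. A subscript $k$ denotes base change along the map $\Lam\to\cO$ sending $\kappa$ to $\epsilon^{1-k}$. Let $\mathcal N_k$ be the set of newforms of weight $k$ and level prime to $p$ whose ordinary stabilizations occur in $\h$.

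\begin{prop}\label{hecke}
The scheme $Z_k\otimes E$ is finite \'etale, with geometric points $\mathcal N_k$. The natural map $\cA\to\h$ is an isomorphism, and $\h_k$ embeds in $\prod_{g\in\mathcal N_k}\overline{\Z}_p$.
\end{prop}
\begin{proof}
Let $(V,L)$ be a geometric point. Suppose that $V$ has a $G$-stable line. By (a) it is not $L$. So $V$ is an extension that splits over $G_p$, with class in $H^1(G,\psi\epsilon^{1-k})$ for some $\psi$ of finite order. The local $H^1$ at each $\ell\in\Sigma$ vanishes, since $1-k\ne0,1$. The group of everywhere locally trivial classes is dual to a subgroup of $H^2(G,\psi^{-1}\epsilon^k)$, which is zero by Soul\'e \cite{So}. Hence $V$ splits. Then $L=V^{I_p}$ is $G$-stable, contradicting (a).

So $V$ is irreducible, and $V=V_g$ by Theorem \ref{pan}(2). As $k\ge3$, both $V$ and its ordinary deformations of weight $k$ are crystalline. In particular $g\in\mathcal N_k$. The group $\tH^1(\ad^0V)$ injects into $H^1(G,\ad^0V)$, because $L$ is determined by $V$. Its classes are crystalline at $p$, and are unramified at $\Sigma$ because the local components of $g$ are generic. Now $H^1_f(\Q,\ad^0V_g)=0$ for every newform of weight at least two without CM by a subfield of $\Q(\zeta_{p^\infty})$ \cite[Theorem 5.4]{NT}. That exception cannot occur in level prime to $p$. Lemma \ref{tangent} gives the first assertion.

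It follows that $\cK$ resolves $\cO_Z$ on $Y_k\otimes E$. So the free $\cO$-module $\cA_k$ embeds in $\prod_{\mathcal N_k}\overline{\Z}_p$. Every form in the definition of $\h$ gives a point of $Z$, so $\cA$ surjects onto $\h$. The kernel maps to zero in $\cA_k$ for infinitely many $k$. Since $\cA$ is free over $\Lam$, the kernel is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be the localization of $\I$ at a height one prime, with fraction field $K$. The lattice $T_\lambda\otimes A$ with its unramified line is an ordinary pair, and defines $\zeta\in Z(A)$. Propositions \ref{dual}, \ref{jac} and \ref{hecke} give $\eta_\lambda A=\mathrm{Fitt}_A(\zeta^*\Omega_{Z/\Lam})$.

Over $K$, the Selmer complex has Euler characteristic $-2+3-1=0$. It has no $\tH^0$ or $\tH^3$, because $W$ and $W(1)$ have no $G$-invariants. So $\tH^1(W\otimes K)$ and $\tH^2(W\otimes K)$ have the same dimension. If it is positive, both sides of the theorem vanish by Lemma \ref{tangent}. If it is zero, then $\tH^2(W)\otimes A=\tH^1(W\otimes K/A)$, and we apply Lemma \ref{tangent} with $X=K/A$.
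\end{proof}

\section{The lattice in the cohomology of the modular curve}

From now on $f$ is as in Theorem \ref{bk}. Take $\Sigma$ non-empty and containing the primes dividing $N$. Let $\lambda:\h\to\cO$ be the point given by $f$, and let $\eta$ generate $\eta_\lambda$. In this section we locate $T_\lambda$ in \'etale cohomology.

\subsection{}
Let $M\ge5$ have prime divisors exactly $\Sigma$, and be divisible by the levels of all $g\in\mathcal N_k$ and by the product of the prime-to-$p$ conductors of $\bc_1,\bc_2$. Let $Y_\Gamma$ be the modular curve for $\Gamma=\Gamma_0(M^2)\cap\Gamma_1(M)$, and assume that $\mu_{M^2}\subset\cO$. We take cohomology of $Y_{\Gamma,\overline\Q}$ with coefficients in $\mathrm{Sym}^{k-2}$ of the $H^1(-,\cO)$ of the universal elliptic curve. The pairing on coefficients is normalized by $\langle a^{k-2},b^{k-2}\rangle=\langle a,b\rangle^{k-2}$. A form $g$ gives the de Rham class $\omega_g=g(q)\,(dt/t)^{k-2}\,dq/q$.

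If $X$ is an $\cO[G_p]$-module with $X(j)$ unramified, put $D(X)=(X(j)\otimes\hat{\Z}_p^{\mathrm{ur}})^{G_p}$. For finite free $X$, this is a lattice in $D_{\mathrm{dR}}(X\otimes E)$. It is non-canonically isomorphic to $X$, compatibly with endomorphisms \cite[section 1.7]{FK}.

\begin{thm}[Hida \cite{H1}, Ohta \cite{O1}, Kings--Loeffler--Zerbes {\cite[sections 7 and 9.5]{KLZ}}]\label{ohta}
The ordinary parts of $H^1_c$ and $H^1$ are free over $\cO$, and are in perfect duality with values in $\cO(1-k)$. Each of them lies in an exact sequence of free $\cO$-modules
$$0\to H_1\to H\to H_2\to0$$
with $H_1$ and $H_2(k-1)$ unramified at $p$. The Hecke module $D(H_2)$ is isomorphic to $S_k(\Gamma,\cO)^{\mathrm{ord}}$ for $H^1_c$, and to $M_k(\Gamma,\cO)^{\mathrm{ord}}$ for $H^1$. On cusp forms, this isomorphism is given by $g\mapsto\omega_g$ and the de Rham comparison.
\end{thm}

The references work at level $\Gamma_1(M^2p)$. One passes to $\Gamma\cap\Gamma_0(p)$ by taking invariants under a group of order prime to $p$. One then passes to $\Gamma$ by the degeneracy maps, whose composite is $T_p$ and which are isomorphisms on ordinary parts for $k\ge3$.

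\subsection{}
For $\ell\in\Sigma$, the map $z\mapsto\ell z$ defines an \'etale cover $\pi_\ell$ of degree $\ell$ from $Y_\Gamma$ to the curve of level $\Gamma_0(M^2/\ell)\cap\Gamma_1(M)$. Put $e=\prod_{\ell\in\Sigma}(1-\ell^{-1}\pi_\ell^*\pi_{\ell*})$. This is an integral self-adjoint idempotent. It commutes with $G$, the diamond operators, and the $T_n$ for $(n,M)=1$. On $q$-expansions it acts by
$$g\mapsto g^\Sigma=\sum_{(n,M)=1}a_n(g)q^n.$$
So on its image the Hecke eigenspaces of forms are one-dimensional. Moreover the integral forms, and the integral cusp forms, are dual to their Hecke algebras under $(g,T)\mapsto a_1(Tg)$.

Let $H$ be the localization of $eH^1_c$ at the maximal ideal of $f$ for these operators, which include $T_p$. Let $\fH$ be the algebra they generate on $H$, and $H'\subset eH^1$ the summand dual to $H$. Then $H\otimes E$ is the sum of the $V_g$ for $g\in\mathcal N_k$ and of one line, unramified at $p$, for each Eisenstein eigensystem. The ring $\fH$ is reduced, and its cuspidal quotient is $\h_k$. Since $H_1$ is dual to $H'_2$, Theorem \ref{ohta} gives
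$$H_1\cong\fH,\qquad H_2\cong\Hom_\cO(\h_k,\cO).$$

The next result is akin to the surjectivity of Sharifi's map $\Upsilon$, which Ohta \cite{O2} studied by a different method.

\begin{prop}\label{generate}
The module $H$ is generated by $H_1$ over $\fH[G]$. Hence the image of $H$ in $V_f$ is a multiple of $T_\lambda$, and $H_1$ surjects onto its unramified line.
\end{prop}
\begin{proof}
Let $x$ generate $H_1$, and let $C\subset H_2$ be the $\fH$-span of the images of the $gx$ for $g\in G$. By Propositions \ref{moduli} and \ref{hecke}, $C$ is isomorphic to the image of $P_{(1,1)}$ in $H^0(Z_k\otimes E,\cL)$. By Proposition \ref{dual}, this is $\Hom_\cO(\h_k,\cO)$. So $C\cong H_2$. The endomorphism ring of this module is $\h_k$, and therefore $C=\nu H_2$ for a non-zero-divisor $\nu\in\h_k$. Lift $\nu$ to a non-zero-divisor of $\fH$. We must show that it is a unit.

Suppose not. As $\nu$ is injective on $H_2$, the module $H_1/\nu\cong\fH/\nu$ embeds in $H/\nu$. It is $G$-stable, since $C=\nu H_2$. So $G$ acts on it by a character $\psi_1:G\to(\fH/\nu)^\times$, unramified at $p$. By the Eichler--Shimura relation, the pseudocharacter of $\fH$ is $\psi_1+\psi_2$ modulo $\nu$, with $\psi_2\epsilon^{k-1}$ unramified at $p$. Also $T_p\equiv\psi_1(\Fr_p)+p^{k-1}(\psi_2\epsilon^{k-1})(\Fr_p)$.

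Such pairs of characters, with the same reductions as $(\psi_1,\psi_2)$, are classified by $\cO[\Delta\times\Delta]$. This ring is reduced, and each of its characters gives an Eisenstein eigensystem of $\fH$. So the projection to $\fH/\nu$ factors as
$$\fH\to\cO[\Delta\times\Delta]\to\fH/\nu.$$
The kernel $J$ of the first map is thus contained in $\nu\fH$. Since $\fH/J$ is $\cO$-free, $\nu$ is a non-zero-divisor on it. Hence $J=\nu J$, and $J=0$ by Nakayama's lemma. This is impossible, because $\fH$ has a cuspidal point.
\end{proof}

\section{Periods and Tamagawa numbers}

It remains to translate Theorem \ref{main} into the language of Bloch and Kato.

\subsection{}\label{conj}
Write $x\sim y$ if $x/y$ is a $p$-adic unit. For a finite $\cO$-module $X$, let $[X]$ generate its Fitting ideal, and define the index $[X:X']$ of commensurable modules accordingly. Write $L(s)=L(\ad^0f,s)=\prod L_\ell(s)$, and let $L^\Sigma$ omit the factors at $\Sigma$.

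Choose a stable lattice $T\subset V_f$ and a lattice $D\subset D_{\mathrm{dR}}(V_f)$. Put $W=\ad^0T$ and $W_\infty=W\otimes E/\cO$. Let $\mathfrak t$ be the image of $\ad^0D$ modulo $\Fil^1$; it is a lattice in the tangent space of $W(1)$. Let $\Omega$ be the determinant of the period map $2\pi i\,W^-\otimes\C\to\mathfrak t\otimes\C$. The Tamagawa factors are
$$c_\ell=L_\ell(1)\,[H^1_f(\Q_\ell,W(1))]\quad(\ell\ne p),\qquad c_p=L_p(1)\,[H^1_f(\Q_p,W(1)):\exp\mathfrak t].$$
The groups $H^1_f(\Q,W)$ and $H^1_f(\Q,W(1))$ are finite, by \cite{NT} and global duality. The $p$-part of the conjecture is then the formula
\begin{equation*}\tag{BK}
\frac{L(1)}{\Omega}\sim\frac{[H^1_f(\Q,W_\infty)]\,\prod_\ell c_\ell}{[H^0(\Q,W_\infty)]\,[H^0(\Q,W_\infty(1))]}.
\end{equation*}
Here $H^1_f(\Q,W_\infty)$ is dual to the Tate--Shafarevich group of $W(1)$ \cite{Fl}. The validity of (BK) does not depend on $T$ or $D$ \cite{BK,FP}.

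We take $T$ to be the image of $H$, with unramified line $T_1$ and quotient $T_2$. We take $D=D(T_1)\oplus D(T_2)$, viewing $D(T_2)$ inside $\Fil^1D_{\mathrm{dR}}(V_f)$.

\begin{lem}\label{period}
We have $(k-1)!\,L^\Sigma(1)/\Omega\sim\eta/|\Delta|$.
\end{lem}
\begin{proof}
The lattice $D(T_2)$ is the projection of $\Hom_\cO(\h_k,\cO)$ to the line of $f^\Sigma$. So it is generated by $\eta^{-1}\omega_{f^\Sigma}$. The dual lattice $T'\subset H'$ belongs to the conjugate form $\bar f$. Since $H_1\to T_1$ is surjective, $T'_2$ is saturated in $H'_2$. So $D(T'_2)$ is generated by $\omega_{\bar f^\Sigma}$. As $D(T'_2)$ is dual to $D(T_1)$, the module $\Fil^1\ad^0D$ is generated by
$$\theta:x\mapsto\eta^{-1}\langle x,\omega_{\bar f^\Sigma}\rangle_{\mathrm{dR}}\ \omega_{f^\Sigma}.$$

Both $W$ and $\ad^0D$ are unimodular for the trace form. Also $W$ is the orthogonal sum of $W^-$ and $\cO F_\infty$, where $F_\infty$ is complex conjugation. Therefore $\Omega\sim(2\pi i)^2\tr(F_\infty\theta)$. The de Rham pairing is $(2\pi i)^{1-k}$ times the Betti pairing, and $F_\infty\omega_{f^\Sigma}=\pm\overline{\omega_{\bar f^\Sigma}}$. The Betti pairing of this class with $\omega_{\bar f^\Sigma}$ is, up to powers of $2$ and $i$,
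$$\pi^{2k-2}\|f^\Sigma\|^2,\qquad\text{where }\ \|g\|^2=\int_{Y_\Gamma(\C)}|g|^2y^{k-2}\,dx\,dy.$$
So $\Omega\sim\pi^{k+1}\|f^\Sigma\|^2/\eta$.

By Rankin's method \cite{Sh}, the series
$$\sum_{(n,M)=1}|a_n(f)|^2n^{-s}=\frac{\zeta^\Sigma(s-k+1)\,L^\Sigma(s-k+1)}{\zeta^\Sigma(2s-2k+2)}$$
has residue $(4\pi)^k\|f^\Sigma\|^2/((k-1)!\,\mathrm{vol}\,Y_\Gamma)$ at $s=k$. The volume is $\frac\pi6M^2\varphi(M)\prod_{\ell\in\Sigma}(1+\ell^{-1})$. Hence
$$4^k\pi^{k+1}\|f^\Sigma\|^2=(k-1)!\,M^2\varphi(M)\,L^\Sigma(1).$$
Finally, $M^2\varphi(M)\sim|\Delta|$.
\end{proof}

\subsection{}
The submodules $W^+$ and $W^0$ are orthogonal complements under the trace form. So the local condition $U^\perp$ for $W(1)$ that is dual to $U$ lies in a triangle
$$R\Gamma(\Q_p,W^+(1))\to U^\perp\to R\Gamma_f(\Q_p,\cO(1)).$$

\begin{lem}\label{local}
The group $H^1(U^\perp)$ is a submodule of $H^1_f(\Q_p,W(1))$ of finite index $j$, and $(k-1)!\,c_p\sim j\,[H^2(U^\perp)]$.
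\end{lem}
\begin{proof}
The triangle gives the exact sequence
$$0\to H^1(W^+(1))\to H^1(U^\perp)\to H^1_f(\cO(1))\to H^2(W^+(1))\to H^2(U^\perp)\to0.$$
Thus $H^1(U^\perp)$ has rank two. It injects into $H^1(\Q_p,W(1))$, because $(W/W^0)(1)$ has no invariants. The tangent spaces of $W^0(1)$ and $W(1)$ agree, so $H^1(U^\perp)\otimes E$ is the image of the exponential map. This proves the first assertion.

The lattice $\mathfrak t$ is an extension of $D(\cO(1))$ by $D(W^+(1))$. We have $[H^1_f(\cO(1)):\exp D(\cO(1))]\sim1-p^{-1}$. Let $\alpha,\beta$ be the roots of the Hecke polynomial of $f$ at $p$, with $\alpha$ a unit. The character $W^+(1)$ is an unramified twist of $\epsilon^k$, and its local Tamagawa number formula reads
$$\frac{[H^1(W^+(1)):\exp D(W^+(1))]}{[H^2(W^+(1))]}\sim\frac{1-\alpha/(p\beta)}{(k-1)!}.$$
This is \cite[Theorem 4.2]{BK} for the trivial twist, and a case of \cite{BB} in general. The remaining factor $1-\beta/(p\alpha)$ of $L_p(1)^{-1}$ is a unit, since $k\ge3$. Multiplying along the exact sequence gives the lemma.
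\end{proof}

\begin{proof}[Proof of Theorem \ref{bk}]
By Proposition \ref{generate}, $W=\ad^0T_\lambda$. As $\eta\ne0$, Theorem \ref{main} and Lemma \ref{period} give
$$(k-1)!\,L^\Sigma(1)/\Omega\sim[\tH^2(W)]\sim[\tH^1(W_\infty)].$$
Let $\mathrm{Sel}$ be the image of $\tH^1(W_\infty)$ in $H^1(G,W_\infty)$. We have $\tH^0(W_\infty)=0$, because an endomorphism that commutes with $G$ and preserves a generating line is scalar. So local duality gives an exact sequence
$$0\to H^0(\Q,W_\infty)\to H^2(U^\perp)^\vee\to\tH^1(W_\infty)\to\mathrm{Sel}\to0.$$
Poitou--Tate duality gives a second one:
\begin{multline*}
0\to H^1_f(\Q,W_\infty)\to\mathrm{Sel}\to\Big(\frac{H^1_f(\Q_p,W(1))}{H^1(U^\perp)}\Big)^\vee\oplus\bigoplus_{\ell\in\Sigma}H^1_f(\Q_\ell,W(1))^\vee\\ \to H^1_f(\Q,W(1))^\vee\to0.
\end{multline*}
It is exact on the right because $H^1_f(\Q,W(1))=H^0(\Q,W_\infty(1))$ injects into $H^1_f(\Q_\ell,W(1))=H^0(\Q_\ell,W_\infty(1))$ for any $\ell\in\Sigma$. Together the two sequences give
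$$[\tH^1(W_\infty)]\sim\frac{[H^1_f(\Q,W_\infty)]\cdot j\,[H^2(U^\perp)]\cdot\prod_{\ell\in\Sigma}c_\ell L_\ell(1)^{-1}}{[H^0(\Q,W_\infty)]\,[H^0(\Q,W_\infty(1))]}.$$
Substitute Lemma \ref{local} and cancel $(k-1)!$. Since $c_\ell\sim1$ outside $\Sigma\cup\{p\}$, the result is (BK).
\end{proof}

\end{document}
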